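\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}
\title{Manifolds, spheres and convex polytopes as topological expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sequence of bounded degree simplicial complexes is a family of \emph{$d$-expanders} if every continuous map to $\R^d$ has a point covered by a fixed fraction of the $d$-faces. We show that this property places almost no restriction on topology. Every closed smooth manifold of dimension at least $d+3$, and in particular the sphere $S^{d+3}$, has a sequence of triangulations that are $d$-expanders. If the manifold is allowed to vary, dimension $d+1$ suffices, which is optimal, and the manifolds can be taken to be covers of a single negatively curved one. We also construct $d$-expanders that are boundaries of convex polytopes of dimension $2d+2$. The case $d=1$ gives simple $4$-polytopes whose graphs are expanders, which settles a problem going back to Kalai.
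\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be the graph of a bounded degree triangulation of the $2$-sphere with $N$ vertices. By the planar separator theorem~\cite{LT}, $G$ can be mapped to the line so that no point is covered by more than $O(\sqrt N)$ edges. An expander behaves in the opposite way. Whatever the map, a median of the images of the vertices is covered by a fixed fraction of the edges. Thus the topology of a space can prevent its triangulations from overlapping heavily. This paper asks how much of this obstruction survives in higher dimensions.

\begin{definition}
Let $K$ be a finite pure simplicial complex and let $1\le d\le\dim K$. Denote by $c_d(K)$ the largest $c$ such that, for every continuous map from the $d$-skeleton of $K$ to $\R^d$, some point lies in the images of at least a $c$-fraction of the $d$-faces. The \emph{degree} of $K$ is the largest number of faces containing a vertex. A sequence $K_1,K_2,\ldots$ is a \emph{family of $d$-expanders} if the degrees are bounded, the numbers of vertices tend to infinity, and $\inf_k c_d(K_k)>0$.
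\end{definition}

Gromov~\cite{Gro} introduced this property, as a counterpart of waist inequalities for Riemannian manifolds. Fox, Gromov, Lafforgue, Naor and Pach~\cite{FGLNP} constructed bounded degree complexes that have it for maps which are affine on each face, and they raised the question for continuous maps. It was answered by Kaufman, Kazhdan and Lubotzky~\cite{KKL} for $d=2$, and by Evra and Kaufman~\cite{EK} for all $d$. Their examples are skeleta of quotients of Bruhat--Tits buildings. These branch along every face, and their topological complexity grows with their size.

Much less is known for manifolds. Thickening these complexes produces manifolds of dimension about $2d$, again of growing complexity. Uniform waist inequalities for maps to $\R^2$ were obtained for covers of manifolds with Kazhdan fundamental group by Bader and Sauer~\cite{BS}, and Fr\k{a}czyk and Lowe~\cite{FL} studied waists of locally symmetric spaces. Zung~\cite{Zun} constructed $3$-manifolds with large width over $\R^2$, using expansion with rational coefficients. For a \emph{fixed} manifold, the only earlier results known to us concern $d=1$. Papasoglu and Swenson~\cite{PS} used expanders to build metrics on $S^3$ that are hard to cut. In unpublished work, Lackenby and Souto constructed triangulations of $S^3$ whose dual graphs are expanders.

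Our main result is that every manifold of slightly higher dimension can be made into a $d$-expander.

\begin{theorem}\label{every}
Let $W$ be a closed smooth manifold of dimension $n\ge4$. There is a sequence of triangulations of $W$ that is a family of $d$-expanders for every $1\le d\le n-3$.

Moreover, there are $c>0$ and Riemannian metrics $h_k$ on $W$ with $|\mathrm{sec}|\le1$, injectivity radius at least $1$, and $\vol(h_k)\to\infty$, with the following property. Every continuous map $(W,h_k)\to\R^{n-3}$ has a fiber whose $1$-neighborhood has volume at least $c\vol(h_k)$.
\end{theorem}

If the topology is allowed to grow, we can reach the last possible value of $d$.

\begin{theorem}\label{optimal}
For every $n\ge2$ and $\e>0$, there is a closed Riemannian $n$-manifold $M$ with sectional curvatures in $[-1-\e,-1]$, and a tower of connected finite covers of $M$, with the following property. The lifts of a triangulation of $M$ to these covers form a family of $d$-expanders for every $1\le d\le n-1$.
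\end{theorem}

The value $d=n$ cannot be included. Gromov~\cite{Gro} showed that every closed $n$-manifold has a map to $\R^n$ whose fibers have size bounded in terms of $n$ alone.

Even convexity does not prevent expansion. Kalai~\cite{Kal} conjectured that the graph of a simple polytope of fixed dimension with $N$ vertices has a separator of size $O(N^{1-\alpha})$, for a specific $\alpha>0$. Loiskekoski and Ziegler~\cite{LZ1,LZ2} disproved this, by constructing simple $4$-polytopes all of whose separators have size $\Omega(N/\log N)$. Their work left open whether such graphs can be expanders.

\begin{theorem}\label{polytopes}
For every $d\ge1$, there is a sequence of simplicial convex polytopes $P_k$ of dimension $2d+2$ whose boundary complexes form a family of $d$-expanders. The graphs of the $P_k$, and the graphs of their polars, are expanders. In particular, there is an infinite family of simple $4$-polytopes, with facets of bounded size, whose graphs are expanders.
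\end{theorem}

Taking products with cubes gives simple polytopes with expander graphs in every dimension $n\ge4$. Dimension $3$ is excluded by planarity.

\medskip

All three proofs start from a tower of quotients $X_k$ of a building, whose expansion is known. The $d$-skeleton of $X_k$ does not embed in a $(d+1)$-manifold when $d\ge2$. However, overlap can be transported by a chain map with rational coefficients, and rationally the obstructions disappear. This gives a tower of $(d+1)$-manifolds $M_k$. We arrange that each $M_{k+1}$ winds around $M_k$ inside $M_k\times\D$, where $\D$ is a disc, as in the classical construction of a solenoid. The whole tower then fits inside a ball. Its earlier levels occupy a volume comparable to that of the last one.

The rest of the paper is organized as follows. Section~\ref{sec:tower} describes the tower and shows how overlap passes through chain maps. Section~\ref{sec:manifold} constructs the manifolds $M_k$. Theorems~\ref{optimal}, \ref{every} and~\ref{polytopes} are proved in Sections~\ref{sec:optimal}, \ref{sec:every} and~\ref{sec:polytopes}, respectively. The last of these does not depend on Section~\ref{sec:manifold}. Throughout, ``bounded'' means bounded independently of the level $k$ of the tower.

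\section{Towers of expanders and a transfer principle}\label{sec:tower}

For a cochain $\alpha$, let $|\alpha|$ denote the number of simplices in its support. We use the following theorem, proved by Evra and Kaufman~\cite{EK} for coefficients in $\Z/2$, and by Kaufman and Mass~\cite{KM} in general. See also Dikstein and Dinur~\cite{DD}.

\begin{theorem}[\cite{EK,KM,DD}]\label{cosystolic}
For every $d\ge1$ and every sufficiently large prime $q$, there is $\eta\in(0,1)$ with the following property. Let $X$ be a finite simplicial complex with $N$ vertices whose universal cover is the building of $PGL_{d+3}(\Q_q)$. Take coefficients in any abelian group.
\begin{enumerate}
\item[(a)] For $1\le i\le d$, every coboundary $\beta\in C^i(X)$ equals $\delta\alpha$ for some $\alpha$ with $|\alpha|\le|\beta|/\eta$.
\item[(b)] For $0\le i<d$, every cocycle $\beta\in C^i(X)$ with $|\beta|<\eta N$ is a coboundary. For $i=0$, this means that $\beta=0$.
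\end{enumerate}
\end{theorem}

The cited papers prove local-to-global criteria. These require coboundary expansion of the proper links, which here are spherical buildings, together with spectral expansion. The latter holds for every connected quotient by~\cite{Opp}, so no Ramanujan property is needed. Their weighted norms are comparable to $|\cdot|/N$, because the degrees are bounded.

Fix $d$ and $q$ as in Theorem~\ref{cosystolic}, and let $\mathcal B$ be the building. The group $PGL_{d+3}(\Q_q)$ has a cocompact lattice~\cite{BH}, which is an infinite finitely generated linear group. Such a group is virtually torsion-free. It is also virtually residually a finite $\ell$-group, for some prime $\ell$ \cite[Chapter~4]{Weh}. Passing to a subgroup of finite index, we obtain a lattice $\Gamma$ which is residually a finite $\ell$-group, and whose nontrivial elements move every vertex of $\mathcal B$ by distance at least $3$.

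Every nontrivial subgroup of $\Gamma$ has a quotient of order $\ell$. Hence there is a chain
\[
\Gamma=\Gamma_0\triangleright\Gamma_1\triangleright\Gamma_2\triangleright\cdots,
\qquad \Gamma_k/\Gamma_{k+1}\cong\Z/\ell .
\]
Put $X_k=\Gamma_k\backslash\mathcal B$. This is a simplicial complex with $N_k=\ell^kN_0$ vertices, and Theorem~\ref{cosystolic} applies to it.

\begin{definition}
An \emph{$L$-sparse map} from a complex $X$ to a complex $K$ is an augmentation preserving chain map $\phi:C_i(X;\Q)\to C_i(K;\Q)$, defined for $0\le i\le d$, such that each simplex of $K$ occurs in $\phi(\sigma)$ for at most $L$ simplices $\sigma$ of $X$.
\end{definition}

The composition of an $L$-sparse map and an $L'$-sparse map is $LL'$-sparse. We shall also use cellular approximation in the following form. A continuous map $f$ between simplicial complexes gives an augmentation preserving chain map $f_\#$ such that, for every simplex $\rho$, the chain $f_\#(\rho)$ is supported on the smallest subcomplex containing $f(\rho)$.

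The next proposition is Gromov's filling argument~\cite{Gro,DKW}, applied to a chain map.

\begin{proposition}\label{transfer}
There is $c=c(d,\eta)>0$ with the following property. Let $K$ be a finite pure complex of dimension at least $d$ that receives an $L$-sparse map from $X_k$, and let $1\le e\le d$. Then, for every continuous map $f$ from the $e$-skeleton of $K$ to $\R^e$, some point lies in the images of at least $cN_k/L$ faces of dimension $e$.
\end{proposition}

\begin{proof}
Let $s$ be the largest number of $e$-faces whose images have a common point. By compactness, every set of sufficiently small diameter meets the images of at most $s$ faces of dimension $e$. Since $K$ is pure, it meets the images of at most $2^{e+1}s$ faces of dimension at most $e$. Triangulate $\R^e$ by a rescaled Freudenthal triangulation $T$, so fine that this applies to the star of every simplex. Each simplex of $T$ has at most $b=b(d)$ cofaces.

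Let $\phi$ be the sparse map. For a rational cochain $\alpha$ on $T$, put $F(\alpha)=\alpha\circ f_\#\circ\phi$. This is a cochain on $X_k$. The map $F$ commutes with $\delta$ in degrees below $e$, and $F(1)=1$. Write $\tau^*$ for the indicator cochain of an oriented simplex $\tau$ of $T$. Then $F(\tau^*)=0$ for all but finitely many $\tau$, and
\[
|F(\tau^*)|\le s':=2^{e+1}sL .
\]

Suppose that $s'$ is less than a sufficiently small multiple of $N_k$, depending on $d$ and $\eta$. By downward induction on $i=\dim\tau\ge1$, we define cochains $H(\tau^*)\in C^{i-1}(X_k;\Q)$ such that
\begin{equation}\label{homotopy}
\delta H(\tau^*)=z_\tau:=F(\tau^*)-H(\delta\tau^*),\qquad |H(\tau^*)|=O_{d,\eta}(s').
\end{equation}
Here $H$ is extended linearly, and we take $H(\tau^*)=0$ whenever $z_\tau=0$.

If $i=e$, then $\tau^*$ is a coboundary on $T$, since $H^e(\R^e)=0$. Hence $z_\tau=F(\tau^*)$ is a coboundary, and Theorem~\ref{cosystolic}(a) supplies $H(\tau^*)$. If $i<e$, then~\eqref{homotopy} in dimension $i+1$ gives $\delta z_\tau=0$. Also $|z_\tau|\le s'+b\cdot O_{d,\eta}(s')<\eta N_k$. By part (b), $z_\tau$ is a coboundary, and part (a) applies again.

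For a vertex $v$ of $T$, the same reasoning gives $z_v=0$, that is, $F(v^*)=H(\delta v^*)$. The map $H$ vanishes on all but finitely many simplices, so we may sum over $v$. We get $1=F(1)=H(\delta1)=0$, a contradiction.
\end{proof}

Consequently, a sequence of pure complexes $K_k$ of dimension at least $d$ is a family of $e$-expanders, for every $e\le d$, as soon as it has the following three properties:
\begin{equation}\label{criterion}
\text{bounded degree,}\quad \Theta(\ell^k)\text{ vertices,}\quad
\text{an $O(1)$-sparse map from $X_k$.}
\end{equation}

\section{Replacing a complex by a manifold of one more dimension}\label{sec:manifold}

Put $m=d+1$. We shall describe a space $E$ and a class $\omega\in H_m(E;\Q)$, and show that any manifold representing a nonzero multiple of $\omega$ has the covers we need.

\subsection{Linearization}

Let $G$ be a group, and let $D$ be a chain complex of $\Z G$-modules with $D_j=0$ for $j\le0$. The Dold--Kan correspondence gives a simplicial abelian group whose normalized chain complex is $D$. Its realization $Z$ is a connected abelian topological group with a cellular action of $G$, and $\pi_j(Z)=H_j(D)$. Evaluating formal sums of simplices in the group gives a surjective equivariant chain map
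\[
\lambda:C_*(Z)\longrightarrow D
\]
on cellular chains. The Hurewicz map followed by $\lambda_*$ is the identity of $H_j(D)$. Write $D_\Q=D\otimes\Q$, and write $H_*(G;\,\cdot\,)$ for group homology with coefficients in a chain complex.

\begin{lemma}\label{linear}
The map $H_m(EG\times_GZ;\Q)=H_m(G;C_*(Z;\Q))\to H_m(G;D_\Q)$ induced by $\lambda$ is surjective.
\end{lemma}

\begin{proof}
Let $\psi$ be induced by the endomorphism $z\mapsto2z$ of $Z$. It commutes with $G$, and $\lambda\psi=2\lambda$. Since $Z$ is connected and abelian, its Pontryagin algebra $H_*(Z;\Q)$ is the free graded commutative algebra on $\pi_*(Z)\otimes\Q$ \cite[Appendix]{MM}. The map $\psi$ acts as $2^r$ on products of $r$ generators. Hence $\lambda_*$ kills these products when $r\ne1$, and it is an isomorphism on the span of the generators.

Let $C'$ be the kernel of $\lambda:C_*(Z;\Q)\to D_\Q$. By the previous paragraph, for $j<m$ the module $H_j(C')$ is annihilated by $P(\psi)$, where
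\[
P(t)=(t-1)\prod_{r=2}^m(t-2^r).
\]
The group $H_{m-1}(G;C')$ has a $\psi$-invariant filtration whose $m$ quotients are subquotients of $H_{m-1-j}(G;H_j(C'))$, for $0\le j<m$. So it is annihilated by $P(\psi)^m$.

The connecting map $\partial:H_m(G;D_\Q)\to H_{m-1}(G;C')$ satisfies $\psi\partial=2\partial$. Therefore $P(2)^m\partial=0$. As $P(2)\neq0$, we get $\partial=0$.
\end{proof}

We apply this to the cochain complex of the building, read backwards. Let
\[
D_j=C_c^{m-j}(\mathcal B;\Z)\qquad(1\le j\le m)
\]
be the group of finitely supported cochains, with differential $\delta:D_j\to D_{j-1}$ for $j\ge2$. All other $D_j$ are zero. The $d$-cochains sit in degree $1$. This is where $m>d$ is used, since it makes $Z$ connected.

Each $D_j$ is a free $\Z\Gamma$-module. Summation over orbits identifies the coinvariants of $D_j$ with $C^{m-j}(X_0;\Z)$. Hence
\begin{equation}\label{top}
H_m(\Gamma;D_\Q)=H^0(X_0;\Q)=\Q\cdot1 .
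\end{equation}

\subsection{An extension of the lattice}

For Theorem~\ref{every}, we want every step of the tower to be pulled back from the $\ell$-fold cover of the circle, with uniform bounds. We achieve this by enlarging $\Gamma$ in a way that loses no rational homology.

Let $\Xi=\bigsqcup_{k\ge0}\Gamma/\Gamma_k$ and $\Xi'=\bigsqcup_{k\ge0}\Gamma/\Gamma_{k+1}$. The projection $\Xi'\to\Xi$ is a principal $\Z/\ell$-bundle, and $\Gamma$ acts on it by bundle maps. Fix a trivialization $\Xi'=\Xi\times\Z/\ell$. Let $A$ be the group of \emph{bounded} functions $\Xi\to\Z$. The semidirect product $A\rtimes\Gamma$ acts on $\Xi\times\Z/\ell$ by
\[
(a,g)(\xi,j)=(g\xi,\;j+a(g\xi)).
\]
Let $\widehat\Gamma$ be the subgroup of pairs $(a,g)$ that act on $\Xi'$ as $g$ does. Every $g\in\Gamma$ occurs in such a pair, with $a$ taking values in $\{0,\ldots,\ell-1\}$. So we have an exact sequence
\[
1\to\ell A\to\widehat\Gamma\to\Gamma\to1 .
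\]

\begin{lemma}\label{extension}
The map $H_m(\widehat\Gamma;D_\Q)\to H_m(\Gamma;D_\Q)$ is surjective.
\end{lemma}

\begin{proof}
The inclusion $\ell A\subseteq A$ induces an isomorphism on rational homology, since both sides give the exterior algebra of $A\otimes\Q$. Comparing Lyndon--Hochschild--Serre spectral sequences, we see that $H_*(\widehat\Gamma;V)\to H_*(A\rtimes\Gamma;V)$ is an isomorphism for every $\Q\Gamma$-module $V$. The same then holds for every bounded complex of such modules. Finally, $A\rtimes\Gamma\to\Gamma$ has a section.
\end{proof}

Let $\widehat\Gamma$ act on $Z$ through $\Gamma$, and put
\[
E=E\widehat\Gamma\times_{\widehat\Gamma}Z .
\]
By Lemmas~\ref{linear} and~\ref{extension}, there is a class $\omega\in H_m(E;\Q)$ that maps to the element $1$ of~\eqref{top}.

\subsection{The manifold and its covers}

\begin{lemma}\label{framed}
There is a closed smooth submanifold $M\subset\R^{m+2}$ of dimension $m$ with trivial normal bundle, and a map $M\to E$ that takes $[M]$ to a nonzero multiple of $\omega$.
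\end{lemma}

\begin{proof}
Let $E'\subseteq E$ be a finite subcomplex carrying $\omega$. The Thom space $\Sigma^2(E'_+)$ of the trivial plane bundle over $E'$ is a simply connected suspension. It is therefore rationally a wedge of spheres~\cite[\S24]{FHT}, and its rational Hurewicz map is onto. So some map $S^{m+2}\to\Sigma^2(E'_+)$ represents a nonzero multiple of the double suspension of $\omega$. Make this map transverse to the zero section, and let $M$ be the preimage of the zero section. The assertion follows from the Thom isomorphism.
\end{proof}

A map $M\to E$ determines a principal $\widehat\Gamma$-cover $\widehat M\to M$ and an equivariant map $\widehat M\to Z$. Dividing by $\ell A$, we get a principal $\Gamma$-cover $\widetilde M\to M$ and a $\Gamma$-equivariant map $\widetilde M\to Z$. Put
\[
M_k=\Gamma_k\backslash\widetilde M .
\]
This is an $\ell^k$-fold cover of $M$, not necessarily connected. Fix a smooth triangulation and a Riemannian metric on $M$, and lift them to all covers.

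\begin{proposition}\label{covers}
Let $M$ be a closed oriented smooth $m$-manifold, with a map to $E$ that takes $[M]$ to $t\omega$ for some $t\ne0$.
\begin{enumerate}
\item[(a)] For some $L$ and all $k$, there is an $L$-sparse map from $X_k$ to $M_k$.
\item[(b)] There are smooth maps $v_k:M_{k+1}\to\{z\in\mathbb C:|z|=1\}$ that take each fiber of $M_{k+1}\to M_k$ onto the vertex set of a regular $\ell$-gon. Their derivatives of each order are bounded uniformly in $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The action on $\widetilde M$ is free, so we may assume that the map $\widetilde M\to Z$ is cellular. Composing with $\lambda$ gives an equivariant chain map $\theta:C_*(\widetilde M)\to D$. By the choice of $\omega$, the induced map on coinvariants takes the fundamental cycle of $M$ to the constant function $t$ on the vertices of $X_0$.

For an oriented $i$-simplex $\sigma$ of $\mathcal B$ with $i\le d$, define a cochain $\theta_\sigma\in C^{m-i}(\widetilde M)$ by
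\[
\theta_\sigma(\tau)=\theta(\tau)(\sigma).
\]
There are finitely many orbits of simplices $\tau$, each $\theta(\tau)$ has finite support, and $\Gamma$ acts freely on the simplices of $\mathcal B$. Hence $\theta_\sigma$ has finite support. Since $\theta$ is a chain map, $\delta\theta_\sigma=\theta_{\partial\sigma}$.

Let $[\widetilde M]$ be the locally finite fundamental cycle. Form cap products using the ordering of the vertices of each simplex that is lifted from an ordering of the vertices of $M$. With suitable signs depending only on $\dim\sigma$, the formula
\[
\phi(\sigma)=\pm\,t^{-1}\,[\widetilde M]\frown\theta_\sigma
\]
defines an equivariant chain map $C_i(\mathcal B;\Q)\to C_i(\widetilde M;\Q)$ for $i\le d$. For a vertex $v$, the augmentation of $[\widetilde M]\frown\theta_v$ is $\sum_\tau\theta(\tau)(v)=t$, where $\tau$ runs over the positively oriented $m$-simplices. So we may choose the signs to make $\phi$ preserve the augmentation.

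By equivariance, freeness and cocompactness, there is $L$ such that each simplex of $\widetilde M$ occurs in $\phi(\sigma)$ for at most $L$ simplices $\sigma$. Dividing by $\Gamma_k$ gives the required map.

(b) Write the elements of $\widehat\Gamma$ as $\gamma=(a_\gamma,g_\gamma)$. Choose a smooth compactly supported function $\rho$ on $\widehat M$ with $\sum_\gamma\rho(\gamma^{-1}x)=1$ for all $x$, and put
\[
s(x,\xi)=\sum_{\gamma\in\widehat\Gamma}\rho(\gamma^{-1}x)\,a_\gamma(\xi)
\qquad(x\in\widehat M,\ \xi\in\Xi).
\]
The group law $a_{\gamma\gamma'}=a_\gamma+a_{\gamma'}\circ g_\gamma^{-1}$ gives $s(\gamma x,g_\gamma\xi)=s(x,\xi)+a_\gamma(g_\gamma\xi)$. Therefore the function
\[
(x,\xi,j)\longmapsto\exp\bigl(2\pi i\,(s(x,\xi)-j)/\ell\bigr)
\]
on $\widehat M\times\Xi'$ is $\widehat\Gamma$-invariant. It descends to $\widehat\Gamma\backslash(\widehat M\times\Xi')=\bigsqcup_kM_{k+1}$, and we let $v_k$ be its restriction to $M_{k+1}$.

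A fiber of $M_{k+1}\to M_k$ is obtained by varying $j$, so its image is a regular $\ell$-gon. On a compact subset of $\widehat M$ that covers $M$, only finitely many $\gamma$ contribute to $s$, and each $a_\gamma$ is bounded on all of $\Xi$. This gives the uniform bounds on the derivatives.
\end{proof}

\section{Negatively curved manifolds---Proof of Theorem~\ref{optimal}}\label{sec:optimal}

Take $d=n-1$, so that $m=n\ge2$, and let $M'\to E$ be given by Lemma~\ref{framed}. The space $E$ is path connected, $\pi_1(E)$ maps onto $\Gamma$, and $\Gamma$ is finitely generated. Join the components of $M'$ by connected sums. Then add finitely many summands $S^1\times S^{n-1}$, mapped to loops in $E$ through the first factor. These operations do not change the represented class. So we may assume that $M'$ is connected and that $\pi_1(M')\to\Gamma$ is onto.

By Ontaneda's theorem~\cite{Ont}, there is a closed connected oriented Riemannian $n$-manifold $M$ with sectional curvatures in $[-1-\e,-1]$, together with a map $M\to M'$ of degree one. The composite map to $E$ represents a nonzero multiple of $\omega$. Maps of degree one are surjective on fundamental groups, so the covers $M_k$ are connected. By Proposition~\ref{covers}(a), their triangulations satisfy~\eqref{criterion}. \qed

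\section{Triangulations of a given manifold---Proof of Theorem~\ref{every}}\label{sec:every}

Take $d=n-3$, so that $m=n-2$, and let $M$ be given by Lemma~\ref{framed}. Let $\D\subset\mathbb C$ be the closed unit disc. Put $U_k=M_k\times\D$, with the product metric $g_k$. A tubular neighborhood of $M$ in $\R^n$ is a copy of $U_0$. Using a coordinate chart, we regard $U_0$ as a subset of $W$.

Let $\pi:M_{k+1}\to M_k$ be the covering map, and define
\[
\iota_k:U_{k+1}\to U_k,\qquad
\iota_k(x,z)=\Bigl(\pi(x),\ \frac{v_k(x)}2+\frac z{10\ell}\Bigr).
\]
Over each point of $M_k$, the image consists of $\ell$ discs of radius $1/(10\ell)$. Their centers are at least $\sin(\pi/\ell)\ge2/\ell$ apart. So $\iota_k$ is an embedding, and its image lies in $\{|z|\le0.6\}$. By Proposition~\ref{covers}(b), the derivatives of $\iota_k$ and of its inverse are bounded uniformly in $k$. We thus have nested domains
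\[
W\supset U_0\supset U_1\supset U_2\supset\cdots .
\]

Fix a metric $g_{-1}$ on $W$. Fix also a smooth function $\chi:\D\to[0,1]$ that equals $1$ for $|z|\le0.7$ and $0$ for $|z|\ge0.8$. Define $\chi_k(x,z)=\chi(z)$ on $U_k$, and extend it by zero to $W$. Starting from $h_{-1}=g_{-1}$, put
\[
h_k=(1-\chi_k)h_{k-1}+\chi_kg_k .
\]

We claim that the metrics $h_k$ have uniformly bounded geometry. Given $p\in W$, let $j\le k$ be the largest index such that $p$ lies in the part $\{|z|\le0.9\}$ of $U_j$. If there is no such index, then $h_k=g_{-1}$ on a ball of fixed radius about $p$. Otherwise, a $g_j$-ball of fixed radius about $p$ lies in $U_j$ and misses the supports of $\chi_{j+1},\ldots,\chi_k$. On this ball,
\[
h_k=(1-\chi_j)g_{j-1}+\chi_jg_j .
\]
In product coordinates on $U_j$, this metric is uniformly comparable to the Euclidean one, and its derivatives are uniformly bounded. Hence the curvature of $h_k$ is bounded and its injectivity radius is bounded below.

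The same description shows that $\vol(h_k)=O(\sum_{j\le k}\ell^j)=O(\ell^k)$. On the part $\{|z|\le0.7\}$ of $U_k$ we have $h_k=g_k$, so $\vol(h_k)=\Theta(\ell^k)$. After rescaling all the metrics by one constant, we may assume that $|\mathrm{sec}|\le1$ and that the injectivity radius is at least $1$.

A closed $n$-manifold with these bounds has a triangulation whose simplices are $\Lambda$-bi-Lipschitz to a unit regular simplex, where $\Lambda$ depends only on $n$~\cite{BDG,Bow}. Let $T_k$ be such a triangulation of $(W,h_k)$. By volume comparison, $T_k$ has bounded degree and $\Theta(\ell^k)$ vertices.

Consider the inclusion $M_k=M_k\times\{0\}\to W$. For each top simplex $\tau$ of $M_k$, the set $\tau\times\{|z|\le0.7\}$ has bounded diameter and volume bounded below. These sets have disjoint interiors. Hence a ball of bounded radius in $W$ meets only boundedly many simplices of $M_k$. Cellular approximation of the inclusion therefore gives an $O(1)$-sparse map from $M_k$ to $T_k$. Composing it with the map of Proposition~\ref{covers}(a), we see that $T_k$ satisfies~\eqref{criterion}. This proves the first assertion.

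For the second, let $f:W\to\R^{n-3}$ be continuous. By Proposition~\ref{transfer}, some fiber of $f$ meets $\Omega(\ell^k)$ simplices of $T_k$. A ball of radius $2$ meets boundedly many simplices, so this fiber contains $\Omega(\ell^k)$ points at pairwise distances greater than $2$. The unit balls about these points are disjoint, and their volumes are bounded below. \qed

\section{Convex polytopes---Proof of Theorem~\ref{polytopes}}\label{sec:polytopes}

Put $n=2d+2$. We construct the simple polytopes polar to the $P_k$, by repeatedly cutting near ridges. Recall that two facets of a simple polytope that meet are \emph{adjacent}, that is, they share a ridge. Recall also that cutting a simple polytope by a hyperplane that misses its vertices leaves it simple. A facet keeps its name when part of it is cut away. The \emph{slack} of a facet is an affine function that vanishes on it and is positive on the rest of the polytope.

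\subsection{Cleaning a ridge}

\begin{lemma}\label{clean}
Let $Q$ be a simple $n$-polytope with a ridge $R=A\cap B$. Let $S$ be a nonempty set of at most $s$ vertices of $R$. By adding at most $t(s,n)$ inequalities, which remove only points arbitrarily close to $R$, one can obtain a simple polytope $Q'$ with the following properties.
\begin{enumerate}
\item[(i)] The vertices in $S$, and all vertices outside $R$, survive and lie on no new facet.
\item[(ii)] The ridge $R\cap Q'$ misses every facet of $Q$ that is disjoint from $S$.
\item[(iii)] Facets adjacent in $Q$ remain adjacent, and every new facet is adjacent to $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\conv S=\{\lambda_1\le0,\ldots,\lambda_t\le0\}$ with affine functions $\lambda_i$, where $t$ is bounded in terms of $s$ and $n$. A facet that is disjoint from $S$ is disjoint from $\conv S$. It is therefore disjoint from $\{\lambda_1\le\delta_1,\ldots,\lambda_t\le\delta_t\}$ when the $\delta_i>0$ are small enough.

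Let $a,b$ be the slacks of $A,B$. For $i=1,\ldots,t$ in turn, impose the inequality
\[
\mu_i(\lambda_i-\delta_i)\le a+b .
\]
On $R$ it reads $\lambda_i\le\delta_i$. Choose $\delta_i$ small and different from the values of $\lambda_i$ at the current vertices of $R$. Then choose $\mu_i>0$ so small that the inequality holds strictly at all current vertices outside $R$, and removes only points close to $R$. The cutting hyperplane misses all vertices, so the polytope stays simple. Properties (i) and (ii) follow.

Every ridge other than $R$ has a vertex outside $R$, and so survives each cut. The ridge $R$ survives because $S$ does. A cut that creates a facet removes some, but not all, vertices of $A$, so the new facet meets $A$. This proves (iii).
\end{proof}

\subsection{Lifting a model}

Let $Y_k$ be the $d$-skeleton of $X_k$, and let $\pi:Y_{k+1}\to Y_k$ be the covering map. Call two vertices of $Y_k$ \emph{close} if they are equal or adjacent.

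A \emph{model} of $Y_k$ is a simple $n$-polytope with distinct facets $A_u,B_u$, one pair for each vertex $u$ of $Y_k$, subject to the following condition. For each $d$-face $\sigma$, the $n$ facets $A_u,B_u$ with $u\in\sigma$ meet in a vertex $x_\sigma$. We write $R_u=A_u\cap B_u$.

To \emph{clean} a model, apply Lemma~\ref{clean} to each $R_u$ in turn, with $S=\{x_\sigma:u\in\sigma\}$. The result is again a model, and boundedly many facets are added for each $u$. The only facets through $x_\sigma$ are the $n$ listed above. So afterwards $R_u$ meets only facets added during the cleaning, and facets $A_v,B_v$ with $v$ close to $u$. In particular, $R_u\cap R_v=\emptyset$ unless $u$ and $v$ are close.

By Gale's evenness condition, any $d+1$ of the pairs $\{2i-1,2i\}$ span a facet of the cyclic $n$-polytope with $2N_0$ vertices. Its polar is therefore a model of $Y_0$. Let $Q_0$ be the result of cleaning it.

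We now describe \emph{step $k+1$}, which turns the cleaned model $Q_k$ of $Y_k$ into a cleaned model $Q_{k+1}$ of $Y_{k+1}$. Let $\Pi$ be a convex region obtained from the quadrant $\{a,b\ge0\}$ by replacing its corner with $2\ell$ consecutive bounded edges. Let $a_u,b_u$ be the slacks of $A_u,B_u$. For small $\e>0$, put
\[
Q'=\{x\in Q_k:\ (a_u(x),b_u(x))\in\e\Pi\ \text{ for all }u\}.
\]
If $\e$ is small, any slacks that are simultaneously $O(\e)$ at a point of $Q_k$ belong to facets with a common point. They are therefore part of an affine coordinate system. So $Q'$ is locally a product of copies of $\e\Pi$, half-lines and lines, and it is simple.

The ridge $R_u$ is replaced by $2\ell$ facets $F_{u,1},\ldots,F_{u,2\ell}$. Consecutive members of the list $A_u,F_{u,1},\ldots,F_{u,2\ell},B_u$ are adjacent. Every ridge of $Q_k$ other than the $R_u$ survives.

Number the vertices of $Y_{k+1}$ above $u$ as $u_1,\ldots,u_\ell$, and set
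\[
A_{u_j}=F_{u,2j-1},\qquad B_{u_j}=F_{u,2j}.
\]
Near $x_\sigma$, the polytope $Q'$ is a product of $d+1$ copies of $\e\Pi$. Hence, for any choice of one lift of each vertex of $\sigma$, the corresponding $n$ facets meet. So $Q'$ is a model of $Y_{k+1}$. Let $Q_{k+1}$ be the result of cleaning it.

Give the \emph{label} $u$ to the facets $F_{u,j}$, and to the facets added in cleaning the ridges $R_{u_j}$. All facets with label $u$ can be made to lie arbitrarily close to $R_u$. We can thus ensure the following.
\begin{enumerate}
\item[(P1)] Boundedly many facets have any given label.
\item[(P2)] In $Q_{k+1}$, a facet with label $u$ meets only facets of step $k+1$ whose labels are close to $u$, and facets that meet $R_u$ in $Q_k$.
\item[(P3)] In $Q_{k+1}$, the ridges $R_{u_j}$ meet only facets created in step $k+1$.
\item[(P4)] Facets adjacent in $Q_k$ are adjacent in $Q_{k+1}$, except for the pairs $\{A_u,B_u\}$ with $u\in Y_k$. Every facet with label $u$ is within $2\ell+1$ adjacencies of $A_u$ in $Q_{k+1}$.
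\end{enumerate}

\subsection{Degrees, overlap and expansion}

Let $F$ be a facet created in step $k+1\ge2$, with label $u$. By (P2) and (P3), its neighbors in any later polytope were created in steps $k$, $k+1$ or $k+2$.

A neighbor from step $k$ meets $R_u\subseteq A_u$ in $Q_k$, so its label is close to $\pi(u)$. A neighbor from step $k+1$ has a label close to $u$. A neighbor from step $k+2$ has a label $w$ such that $F$ meets $R_w\subseteq A_w$ in $Q_{k+1}$, so $\pi(w)$ is close to $u$. By (P1), $F$ has boundedly many neighbors. The same holds for the facets of $Q_1$, since they meet no facet created after step $2$.

Let $P_k$ be the simplicial polytope polar to $Q_k$. We have shown that its boundary complex has bounded degree. It has $\Theta(\sum_{j\le k}\ell^j)=\Theta(\ell^k)$ vertices. It contains $Y_k$ as a subcomplex, by the map $u\mapsto A_u$. So it satisfies~\eqref{criterion}, and these complexes form a family of $d$-expanders.

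It remains to show that the graphs are expanders. By (P4), the only adjacencies that are ever lost are the pairs $\{A_u,B_u\}$. Each such pair is bypassed by a path $A_u,A_v,B_u$, where $v$ is a neighbor of $u$, and the two adjacencies on this path are never lost. Hence later steps at most double the distances between facets.

Let $G$ be the graph of either $P_k$ or $Q_k$. For a vertex $u$ of $Y_j$ with $j\le k$, define a vertex $x(u)$ of $G$ as follows. In the first case it is $A_u$, and in the second it is any vertex of $A_u$ in $Q_k$. The facets of $Q_k$ have connected graphs of bounded size. So in both cases:
\begin{itemize}
\item the map $x$ is at most $n$-to-one;
\item every vertex of $G$ is at bounded distance from the image of $x$;
\item $x(u)$ and $x(v)$ are at bounded distance whenever $u,v$ are adjacent in some $Y_j$, or $v=\pi(u)$.
\end{itemize}

Color the vertices of $G$ with two colors, and suppose that $\beta$ edges are bichromatic. Since $G$ has bounded degree, only $O(\beta)$ pairs of vertices at bounded distance receive different colors. Give each vertex $u$ of $Y_j$ the color of $x(u)$. Call a color \emph{rare} if it is the less frequent one on $Y_k$, breaking a tie arbitrarily. Let $r_j$ be the number of vertices of $Y_j$ that have the rare color.

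Theorem~\ref{cosystolic}(a) with $i=1$ says that $Y_k$ is an edge expander, so $r_k=O(\beta)$. Every vertex of $Y_j$ has $\ell$ lifts. Hence $\ell r_j\le r_{j+1}+p_j$, where $p_j$ counts the vertices $u$ of $Y_{j+1}$ colored differently from $\pi(u)$. We have $\sum_jp_j=O(\beta)$. Summing over $j<k$ gives
\[
(\ell-1)\sum_{j<k}r_j\le r_k+O(\beta)=O(\beta).
\]
Every vertex of $G$ is at bounded distance from some $x(u)$. So the rare color occurs on $O(\sum_{j\le k}r_j+\beta)=O(\beta)$ vertices of $G$. This proves that the graphs are expanders. \qed

\section{Concluding remarks}

For $d=1$, Section~\ref{sec:polytopes} uses nothing about the $Y_k$ except that they form a tower of covers of expanders. The $2$-lifts of Bilu and Linial~\cite{BL} can be used instead, so the simple $4$-polytopes require no algebraic input. For $d\ge2$, all our constructions rest on Theorem~\ref{cosystolic}.

Theorem~\ref{every} leaves two cases open for a fixed $n$-manifold, namely $d=n-2$ and $d=n-1$. Our method spends one dimension in Lemma~\ref{linear}, and two more on winding each cover around the previous one. Theorem~\ref{polytopes} shows that $d=n-2$ is possible for $S^3$, and the planar separator theorem shows that $d=n-1$ is impossible for $S^2$. We do not know whether triangulations of $S^3$ can be $2$-expanders. Nor do we know whether the dimension $2d+2$ in Theorem~\ref{polytopes} is optimal when $d\ge2$.

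Finally, the overlap in Theorems~\ref{every} and~\ref{polytopes} is carried by the last level of the tower, which makes up a fixed fraction of the complex. We do not claim that the whole complex is a coboundary expander in higher degrees.

\end{document}
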